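\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfh}{\mathfrak{h}}
\newcommand{\mfs}{\mathfrak{s}}
\newcommand{\mft}{\mathfrak{t}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfd}{\mathfrak{d}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcN}{\mathcal{N}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcV}{\mathcal{V}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mcZ}{\mathcal{Z}}
\newcommand{\x}{\mathbf{x}}
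\newcommand{\bfa}{\mathbf{a}}
\newcommand{\sw}{\mathsf{w}}
\newcommand{\Lj}{{}^{L}\!j}
\newcommand{\res}{\mathrm{res}}
\newcommand{\spec}{\mathrm{spec}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tran}{tran}
\DeclareMathOperator{\val}{val}

\title[The twisted endoscopic character relation]{A short proof of the twisted endoscopic character relation for toral supercuspidal $L$-packets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of Oi's theorem that Kaletha's toral supercuspidal $L$-packets satisfy the twisted endoscopic character relation.
The proof needs no condition on the ramification index of the torus, so for large $p$ it applies to every tame quasi-split group and every pinned automorphism.
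We deduce, as Oi does, that Kaletha's and Arthur's packets agree for toral parameters of symplectic and special orthogonal groups.
The main point is a single identity between a Weil index, the character of a finite Weil representation, and the second transfer factor.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $G$ be a connected reductive group over a $p$-adic field $F$.
The local Langlands correspondence should divide the irreducible admissible representations of $G(F)$ into finite sets $\Pi_\phi^G$, indexed by $L$-parameters $\phi$.
For quasi-split classical groups, Arthur \cite{Art13} defined these sets through twisted characters of general linear groups.
For tame groups and regular supercuspidal parameters, Kaletha \cite{Kal19} defined them through Yu's construction \cite{Yu01}.
Oi \cite{Oi26} compared the two definitions for \emph{toral} parameters, which arise from generic characters of positive depth of elliptic maximal tori.

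\begin{thm}[Theorem \ref{thm:Arthur}; {\cite[Theorem 1.1]{Oi26}}]\label{thm:Arthur-intro}
For large $p$, Kaletha's and Arthur's packets for a toral supercuspidal parameter of a quasi-split symplectic or special orthogonal group are equal (up to the outer automorphism in the even orthogonal case).
\end{thm}

Behind this is a character identity.
Let $G$ be quasi-split, let $\theta$ be a pinned automorphism of $G$, and put $\tilde G=G\rtimes\theta$.
Let $H$ be an endoscopic group of $(G,\theta)$ with an $L$-embedding $\xi\colon{}^LH\to{}^LG$.
We write $\Phi_\pi$ and $\Phi_{\tilde\pi}$ for normalized ordinary and twisted characters, and $\Delta$ for the Kottwitz--Shelstad transfer factor without its term $\Delta_{\mathrm{IV}}$.

\begin{thm}[Theorem \ref{thm:main}]\label{thm:main-intro}
Suppose that $p$ is large, in the sense of Section \ref{subsec:p}, and that $\phi=\xi\circ\phi_H$ is a toral supercuspidal parameter of $G$.
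Then there are constants $\Delta^{\spec}_{\phi,\pi}$, for the $\theta$-stable members $\pi$ of $\Pi_\phi^G$, such that
\begin{equation}\label{eq:TECR}
\sum_{\pi}\Delta^{\spec}_{\phi,\pi}\,\Phi_{\tilde\pi}(\delta)
=\sum_{\gamma}\Delta(\gamma,\delta)\sum_{\pi_H\in\Pi^H_{\phi_H}}\Phi_{\pi_H}(\gamma)
\end{equation}
for every strongly regular $\delta\in\tilde G(F)$.
Here $\gamma$ runs over the stable classes of norms of $\delta$.
\end{thm}

The main theorem of \cite{Oi26} (Theorem 1.3 there) is this statement for an involution $\theta$, when either $G=\GL_n$ or the torus attached to $\phi$ splits over an extension of odd ramification index.
The proof there treats elliptic $\delta$ and reduced restricted root systems.
None of these restrictions is needed here.

Oi's proof follows Kaletha's proof for $\theta=1$ \cite[Theorem 6.3.4]{Kal19}.
It expands both sides of \eqref{eq:TECR} by character formulas in the style of \cite{AS09,DS18}, the twisted formula being the subject of a separate paper \cite{Oi25}.
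It then matches the index sets by a descent lemma and applies the theorems of Waldspurger and Ng\^o on Lie algebras.
The constant $\Delta^{\spec}_{\phi,\pi}$ is defined as the ratio of two corresponding terms, and one has to show that this ratio does not depend on $\delta$.
That requires a case-by-case study of roots and their restrictions, which is completed in the two situations above.

We keep this overall plan and replace each of its three steps.

\begin{enumerate}
\item \emph{Characters.}
We use only the topological Jordan decomposition $\delta=\eta\exp Z$.
By Glauberman's fixed point lemma, the twisted character at $\eta\exp Z$ is a linear combination of ordinary toral characters of the connected centralizer $G_\eta$.
So it has the form $\sum_XA(\eta,X)\,\mcD^{G_\eta}(X,Z)$, where $\mcD^{G_\eta}$ is the Fourier transform of an orbital integral (Proposition \ref{prop:descent}).
\item \emph{Transfer.}
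The coefficient $A$ is a function of pairs $(\eta,X)$, and such functions can be transferred just like functions on the group.
One orbit count, used twice, shows that passing to coefficients commutes with transfer (Proposition \ref{prop:commute}).
In the transfer of the coefficient only one norm contributes.
\item \emph{Signs.}
A torus $S$ and its twisted coset $\tilde S$ act on each symmetric restricted root space by unitary transformations.
On the group they generate, the sign in $A$ differs from the second transfer factor by a \emph{character}, built from determinants and spinor norms (Lemma \ref{lem:sign}).
A character is determined on $\tilde S(F)$, up to a constant, by its restriction to $S(F)$.
Thus only an untwisted computation in rank one remains, and no question of well-definedness arises.
\end{enumerate}

The deep results we quote are the descent and Lie algebra transfer theorems of Waldspurger and Ng\^o (Theorem \ref{thm:WN}), which \cite{Oi26} also uses, and the ordinary character formula at topologically unipotent elements (Theorem \ref{thm:Kirillov}).
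We use no result of \cite{Oi25} or \cite{Oi26}.

Several ingredients have earlier sources.
Glauberman's correspondence has been applied to types by Bushnell--Henniart \cite{BH14} and by Cotner--Feng \cite{CF26}.
The latter compare Kaletha's parameters with those of Fargues--Scholze, on inertia in general and completely in some cases.
The link between Weil indices and toral invariants is due to Kaletha and Kottwitz \cite[\S4]{Kal15}, and spinor norms enter the subject in \cite{FKS23}.
Inflation of $\chi$-data comes from \cite{KalDC}, and the variation of $\Delta_{\mathrm{III}}$ along a twisted torus was exploited in \cite{Mez13} and \cite{Oi26}.
Lemma \ref{lem:count} is a variant of the counting arguments in \cite[\S3]{Wal08} and \cite{Kal15}.
Theorem \ref{thm:Arthur-intro} is deduced from Theorem \ref{thm:main-intro} by Oi's induction.

\medbreak
\noindent{\bfseries Organization of this paper.}\quad
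Sections \ref{sec:notation} and \ref{sec:packets} fix notation and recall the packets.
Section \ref{sec:TCF} proves the twisted character formula.
Section \ref{sec:endoscopy} describes norms and the transfer factor on a torus, and Section \ref{sec:transfer} transfers coefficient functions.
Section \ref{sec:TECR} proves the two theorems.

\section{Notation and assumptions on $p$}\label{sec:notation}

\subsection{Notation}

\subsubsection{Fields}
The field $F$ has ramification index $e_F$ over $\Q_p$, Galois group $\Gamma$, Weil group $W_F$, wild inertia group $P_F$, and upper ramification groups $I_F^r$.
The valuation $\val$ is normalized on $F$.
We fix a character $\psi$ of $F$ that is trivial on $\mfp_F$ but not on $\mcO_F$.
The quadratic character of a cyclic group of even order is written $\sgn$.

\subsubsection{Groups}
We fix a pinning of the quasi-split group $G$, with torus $T$ and absolute Weyl group $\Omega$.
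The automorphism $\theta$ is defined over $F$, preserves the pinning and has finite order; it may be trivial.
Put $G^+=G\rtimes\langle\theta\rangle$ and $\tilde G=G\theta$.
For $\delta\in G^+$, let $G_\delta$ be its connected centralizer in $G$ and $\mfg_\delta=\Lie G_\delta$.

A $\theta$-stable irreducible representation $\pi$ of $G(F)$ extends to $G^+(F)$.
The character of an extension is a locally constant function on the strongly regular elements of $\tilde G(F)$, well defined up to a scalar \cite{HL17}.
Its product with $|\det(1-\delta\mid\mfg/\Lie Z_G(G_\delta))|^{1/2}$ is $\Phi_{\tilde\pi}(\delta)$.

\subsubsection{Weil indices}
Choose a positive definite form on $X_*(T)\otimes\Q$ invariant under $\Omega$, $\Gamma$ and $\theta$.
It extends uniquely to an invariant non-degenerate symmetric form $\langle\,,\rangle$ on $\mfg$, by which we identify $\mfg$ with its dual.
The other groups below have Cartan subalgebra $\Lie(T)^\theta$, and receive such forms in the same way.

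For a non-degenerate subspace $U$, let $\gamma_\psi(U)$ be the Weil index of $\psi(\frac12\langle v,v\rangle)$.
It is multiplicative in $U$, and is $1$ if $U$ is hyperbolic.
Let $E/E_0$ be a quadratic extension of finite extensions of $F$, with sign character $\kappa$ and Langlands constant $\lambda$ for $\psi\circ\Tr_{E_0/F}$, so that $\lambda^2=\kappa(-1)$.
For a Hermitian space $(M,h)$ over $E$,
\begin{equation}\label{eq:Weil-index}
\text{the Weil index of $\psi(\Tr_{E_0/F}h(v,v))$ is $\lambda^{\dim M}\kappa(\det h)$}
\end{equation}
\cite[Lemma 1.2]{JL70}.

\subsubsection{Fourier transforms}
Let $X,Y$ be regular semisimple elements of the Lie algebra $\mathfrak j(F)$ of a connected reductive group $J$.
Let $\hat\iota^J(X,Y)$ be the normalized Fourier transform of the orbital integral at $X$ \cite{Wal97}, \cite[\S4.2]{Kal19}.
It is the Fourier transform of the Liouville measure on $\Ad(J(F))X$, multiplied by the square root of the absolute value of the Weyl discriminant of $Y$.
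Put
\[
\mcD^J(X,Y)=\gamma_\psi(\mathfrak j)\,\hat\iota^J(X,Y),\qquad
S\mcD^J(X,Y)=\sum_{X'}\mcD^J(X',Y),
\]
where $X'$ runs over the $J(F)$-classes in the stable class of $X$.

\subsection{Assumptions on $p$}\label{subsec:p}
We assume that $G$ is tamely ramified, that $p$ is odd and divides neither $|\Omega|$ nor the order of $\theta$, and that $p\geq(2+e_F)n$, where $n$ is the dimension of a faithful representation of $G$.
For an involution these are the assumptions of \cite[\S2.2]{Oi26}.
Every maximal torus is then tame.

The inequality makes the exponential map converge on all topologically nilpotent elements \cite[Appendix B]{DR09}.
In particular $(e^z-1)/z$ is a principal unit when $z$ is a nonzero value of a root on such an element.
Convergence passes to centralizers and to endoscopic groups, whose maximal tori are tori of $G$ up to isogenies of degree prime to $p$.
It is the reason for the inequality in the results we quote from \cite{Kal19,FKS23} (see \cite[\S1.2]{Kal22}), and like those papers we apply them to $H$ as well.
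A reader who prefers to quote them literally should choose $n$ to serve for $H$ too.

\subsection{Pairs and coefficient functions}\label{subsec:pairs}
Call $\eta\in G^+(F)$ \emph{topologically semisimple} if $\Ad(\eta)$ has finite order prime to $p$.
A \emph{pair} in $\tilde G$ is $(\eta,Z)$, where $\eta\in\tilde G(F)$ is topologically semisimple and $Z\in\mfg_\eta(F)$ is semisimple.

Call $\delta\in G^+(F)$ \emph{bounded} if $\Ad(\delta)$ generates a relatively compact group.
A bounded semisimple $\delta$ can be written as $\eta\exp Z$ with $\eta$ topologically semisimple and $Z\in\mfg_\eta(F)$ topologically nilpotent.
To see this, take the topological Jordan decomposition of $\Ad(\delta)$ and lift its unipotent part along $G_{\mathrm{der}}\to G_{\mathrm{ad}}$, an isogeny of degree prime to $p$.

\begin{defn}
Let $A$ be a $G(F)$-invariant function of pairs $(\eta,X)$, vanishing unless $X$ lies in one regular semisimple $G(\overline F)$-class.
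A function $\Phi$ \emph{has coefficient function} $A$ if
\[
\Phi(\eta\exp Z)=\sum_{X\in\mfg_\eta(F)/G_\eta(F)}A(\eta,X)\,\mcD^{G_\eta}(X,Z)
\]
for all pairs $(\eta,Z)$ with $Z$ topologically nilpotent and $\eta\exp Z$ strongly regular.
\end{defn}

The sum is finite, and $A$ determines $\Phi$ on the bounded strongly regular elements.

\section{Kaletha's toral supercuspidal $L$-packets}\label{sec:packets}

\subsection{Toral supercuspidal representations}\label{subsec:Yu}
In this subsection $G$ need not be quasi-split.
Let $S$ be an elliptic maximal torus with roots $\Phi$, and let $\vartheta$ be a character of $S(F)$.
Choose $X\in\mfs(F)$ with $\vartheta(\exp Y)=\psi(\langle X,Y\rangle)$ for all $Y\in\mfs(F)_{0+}$; we say that $X$ \emph{represents} $\vartheta$.
The character $\vartheta$ is \emph{generic of depth} $r>0$ if it is trivial on $S(F)_{r+}$ and $\val\langle X,H_\alpha\rangle=-r$ for all $\alpha\in\Phi$, where $H_\alpha=d\alpha^\vee(1)$.
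In that case $X$ is regular.

Let $\x$ be the point of the reduced building attached to $S$.
Put $P=G(F)_{\x,r/2}$ and $K=S(F)P$.
Then $K=S(F)J$ for Yu's subgroup $J=(S,G)_{\x,(r,r/2)}$.
A quotient of $J$ is the Heisenberg group of the finite symplectic space
\[
V=\mfs^\perp(F)_{\x,r/2}/\mfs^\perp(F)_{\x,r/2+},\qquad (v,v')\mapsto\psi(\langle X,[v,v']\rangle).
\]
The identification \cite[\S11]{Yu01} is defined by root subgroups, so it is preserved by every $F$-automorphism of $G$ fixing $X$.
Hence, for any group $\Sigma$ acting by such automorphisms, the Heisenberg--Weil representation gives a representation $\omega$ of $\Sigma\ltimes J$.
Yu's representation is
\[
\pi(S,\vartheta)=\cInd_K^{G(F)}\rho,\qquad \rho(sj)=\vartheta(s)\,\omega(s\ltimes j).
\]

\begin{thm}[{\cite[Theorem 4.3.5]{FKS23}}]\label{thm:Kirillov}
For regular semisimple, topologically nilpotent $Y$, we have $\Phi_{\pi(S,\vartheta)}(\exp Y)=\hat\iota^G(X,Y)$.
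\end{thm}

This is the case of the cited formula in which the topologically semisimple part is $1$.
The construction used there multiplies $\vartheta$ by a quadratic character, which does not affect $X$.

\subsection{$L$-packets}\label{subsec:packets}
A discrete parameter $\phi\colon W_F\to{}^LG$ is \emph{toral of depth} $r>0$ if it is trivial on $I_F^{r+}$ and the centralizer of $\phi(I_F^r)$ in $\hat G$ is a maximal torus containing $\phi(P_F)$.

For a root $\alpha$, let $F_\alpha\supset F_{\pm\alpha}$ be the fields of definition of $\alpha$ and $\{\pm\alpha\}$.
The root is \emph{asymmetric} if they are equal.
Otherwise it is \emph{unramified} or \emph{ramified} according to the quadratic extension $F_\alpha/F_{\pm\alpha}$, which has invariants $\kappa_\alpha$ and $\lambda_\alpha$.
A set of \emph{$\chi$-data} is a $\Gamma$-equivariant family of characters $\chi_\alpha$ of $F_\alpha^\times$ with $\chi_{-\alpha}=\chi_\alpha^{-1}$, extending $\kappa_\alpha$ when $\alpha$ is symmetric.
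It is \emph{minimal} if $\chi_\alpha$ is trivial, unramified, or tame, respectively, in the three cases.
It defines an embedding $\Lj_\chi\colon{}^LS\to{}^LG$ \cite[(2.6)]{LS87} and a function of regular $s\in S(F)$,
\[
d_\chi(s)=\prod_{\alpha\in\Phi/\Gamma}\chi_\alpha(1-\alpha(s)).
\]

Suppose that $\phi$ factors through the image of $\Lj_\chi$, which does not depend on $\chi$.
Write $\phi=\Lj_\chi\circ\phi_{\vartheta_\chi}$, where $\phi_{\vartheta_\chi}$ is the parameter of a character $\vartheta_\chi$ of $S(F)$.
Then
\begin{equation}\label{eq:chi-indep}
\text{$d_\chi\vartheta_\chi$ is independent of $\chi$, up to a constant factor}
\end{equation}
\cite[(3.3), (3.5)]{LS87}, \cite[Lemma 4.6.6]{Kal19}.
For tame $\chi$, the restriction of $\vartheta_\chi$ to $S(F)_{0+}$ is independent of $\chi$; let $X$ represent it.
The parameter $\phi$ is toral of depth $r$ if and only if $S$ is elliptic and $\vartheta_\chi$ is generic of depth $r$.
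Every toral parameter arises in this way \cite[Proposition 6.1.2]{Kal19}.

Let $\chi'$ be the minimal $\chi$-data with $\chi'_\alpha(2\langle X,H_\alpha\rangle)=\lambda_\alpha$ for ramified $\alpha$.
Let $\epsilon$ be the product, over the orbits of $\Gamma\times\{\pm1\}$ in $\Phi$, of the following characters $\epsilon_\alpha$ of $S(F)$.
\begin{itemize}
\item If $\alpha$ is asymmetric or unramified and contributes to $V$, then $\epsilon_\alpha(s)$ is $\sgn$ of the residue of $\alpha(s)$.
It is taken in the multiplicative group or the norm one group of the residue field of $F_\alpha$, respectively.
If $\alpha$ does not contribute, $\epsilon_\alpha=1$.
\item If $\alpha$ is ramified, then $\alpha(s)$ has residue $\pm1$, and $\epsilon_\alpha(s)$ is $1$ or $f(\alpha)$ accordingly.
Here $f(\alpha)=\kappa_\alpha([v,\tau v]/H_\alpha)$ for $0\ne v\in\mfg_\alpha(F_\alpha)$ and $\tau\in\Gamma$ with $\tau\alpha=-\alpha$.
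\end{itemize}
Put $\pi_X=\pi(S,\epsilon\vartheta_{\chi'})$.
If $X'$ is stably conjugate to $X$, its centralizer is identified with $S$.
Transporting $\vartheta_{\chi'}$ to it, and using its own character $\epsilon$, we get $\pi_{X'}$.
Kaletha's packet $\Pi^G_\phi$ consists of the $\pi_{X'}$, one for each $G(F)$-class in the stable class of $X$ \cite[\S5.3]{Kal19}.
It depends only on the equivalence class of $\phi$, and the sum of its characters is stable \cite[Theorem 6.3.2]{Kal19}.

\section{Twisted character formula}\label{sec:TCF}

\subsection{Twisted maximal tori}\label{subsec:tori}
Let $S$ be a maximal $F$-torus in a Borel subgroup of $G_{\overline F}$.
Let $\tilde S$ be the stabilizer of this Borel pair in $\tilde G$, and suppose that $\tilde S(F)\neq\emptyset$.
Let $S^+$ be the group generated by $\tilde S$, and let $S^\natural$ be the identity component of the fixed points of $\tilde S$ in $S$.
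For $\eta\in\tilde S$, the torus $S^\natural$ is maximal in $G_\eta$.

Let $\Phi_\res$ be the set of restrictions of roots to $S^\natural$; see \cite[\S1.3]{KS99}.
The weight space $\mfg_\beta$ of $\beta\in\Phi_\res$ is defined over $F_\beta$ and is stable under $S^+$.
Let $\chi$ be minimal $\chi$-data for $\Phi_\res$, with $\chi_{2\beta}=\chi_\beta$ whenever $2\beta\in\Phi_\res$.
For $g\in S^+(F)$ without fixed vectors in $\mfs^\perp$, put
\[
d_\chi(g)=\prod_{\beta\in\Phi_\res/\Gamma}\chi_\beta\bigl(\det(1-g\mid\mfg_\beta)\bigr).
\]
If $\alpha$ restricts to $\beta$, put $\chi_\alpha=\chi_\beta\circ\Nr_{F_\alpha/F_\beta}$.
This gives tame $\chi$-data for $\Phi$, again written $\chi$, and the two definitions of $d_\chi$ agree on $S(F)$.

Let $g\in S^+(F)$ be topologically semisimple, and let $Z\in\mfs^\natural(F)$ satisfy $d\beta(Z)\ne0$ whenever $\mfg_\beta^g\neq0$.
Put
\begin{equation}\label{eq:d-pair}
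d_\chi(g,Z)=\prod_{\beta\in\Phi_\res/\Gamma}\chi_\beta\Bigl(\det(1-g\mid\mfg_\beta/\mfg_\beta^g)\cdot(-d\beta(Z))^{\dim\mfg_\beta^g}\Bigr).
\end{equation}
The determinants here are units, and each $\chi_\beta$ is tame and trivial on $p^2$.
Hence
\begin{equation}\label{eq:d-scale}
d_\chi(g\exp(p^{2k}Z))=d_\chi(g,Z)\quad\text{whenever $p^{2k}Z$ is topologically nilpotent.}
\end{equation}

\subsection{Descent of twisted characters}
In the rest of this section $S$ is elliptic, and $X\in\mfs^\natural(F)$ represents a generic character $\vartheta$ of depth $r$.
Thus $S^+$ is the stabilizer of $X$ in $G^+$.

A topologically semisimple $g\in S^+(F)$ splits $V$ as $V^g\perp V'$, with $V'=(1-g)V$.
Let $\sw(g)$ be the trace of $g$ in the Weil representation of $\mathrm{Sp}(V')$.
It is multiplicative in orthogonal sums, and is given by the following formulas \cite[Theorems 2.4 and 3.3]{Ger77}, \cite[Theorem 1A]{Tho08}.
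Dimensions and determinants are taken over a finite field $k$, for which $g$ is linear.
\begin{enumerate}
\item[(W1)] If $V=U\oplus U^*$ with $g$-stable Lagrangians $U,U^*$, then $\sw(g)=\sgn\det(g\mid U)$.
\item[(W2)] If the form comes from a skew-Hermitian form over $k$, then $\sw(g)=(-1)^{\dim V'}\sgn\det(g\mid V)$, with $\sgn$ taken in the norm one group.
\item[(W3)] If it comes from a symplectic form over $k$, then
\[
\sw(g)=\sgn\bigl((-1)^{\dim V'/2}\det(1-g\mid V')\bigr).
\]
\end{enumerate}

\begin{prop}\label{prop:descent}
Suppose that $\vartheta$ extends to a character $\vartheta^+$ of $S^+(F)$.
Then $\pi(S,\vartheta)$ has an extension to $G^+(F)$ whose normalized character on $\tilde G(F)$ vanishes at unbounded elements and has a coefficient function $A$.
This function is supported on the $G(F)$-conjugates of the pairs $(\eta,X)$, and
\[
A(\eta,X)=\vartheta^+(\eta)\,\sw(\eta)\,\gamma_\psi(\mfg_\eta)^{-1}.
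\]
\end{prop}

\begin{proof}
The formula $\rho^+(gj)=\vartheta^+(g)\,\omega(g\ltimes j)$ extends $\rho$ to $K^+=S^+(F)P$.
Since $G^+(F)=G(F)K^+$, the compact induction of $\rho^+$ extends $\pi(S,\vartheta)$.
Let $\Theta$ be its character.

Call the $G(F)$-translates of $\Ad(P)X$ \emph{cells}.
They partition the orbit $\mcO=\Ad(G(F))X$, and the stabilizer of the cell $\Ad(P)X$ is $K^+$.
So the stabilizer of each cell $C$ carries a conjugate of $\rho^+$.
Let $\Theta_C$ be its character, extended by zero.
Then $\Theta=\sum_C\Theta_C$ as distributions.
By admissibility only finitely many terms contribute for a given test function.
The first assertion follows, because $K^+$ consists of bounded elements.

Let $\eta\in\tilde G(F)$ be topologically semisimple and $v\in G_\eta(F)$ topologically unipotent.
We compute $\Theta_C(\eta v)$.
If $\eta v$ stabilizes $C$, then so do $\eta$ and $v$, because a prime-to-$p$ power of $\eta$ lies in $Z_G(F)$.
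So let $C$ be $\eta$-stable.
It is a homogeneous space for a pro-$p$ group normalized by $\eta$.
By Glauberman's lemma \cite[13.8, 13.9]{Isa76}, applied to finite quotients, $C^\eta$ is non-empty and is one orbit of the $\eta$-fixed subgroup.
After conjugating we may assume that $X\in C^\eta$, so that $\eta\in\tilde S(F)$ and $C^\eta=\Ad(P^\eta)X$.

The torus $S^\natural$ is elliptic in $G_\eta$.
Up to a factor $2$, the coroots of $G_\eta$ are sums of $\eta$-orbits of coroots of $G$, and these orbits have length prime to $p$.
So $\vartheta|_{S^\natural(F)}$ is generic for $G_\eta$ and is represented by $X$.
Moy--Prasad filtrations are compatible with fixed points of automorphisms of order prime to $p$ \cite[Chapter 12]{KP23}.
Hence $P^\eta$, $J^\eta$ and $V^\eta$ are the objects of Section \ref{subsec:Yu} for $G_\eta$.
In particular $C\mapsto C^\eta$ is a bijection from the $\eta$-stable cells to the cells for $G_\eta$ in $\mcO^\eta$.

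Now $v$ stabilizes $C$ if and only if it stabilizes $C^\eta$.
In that case $v=sj$ with $s\in S^\natural(F)_{0+}$ and $j\in J^\eta$, since $S^\natural(F)/S^\natural(F)_{0+}$ has no $p$-torsion.
The element $s$ acts trivially on $V$.
The Heisenberg--Weil representation of $V=V^\eta\perp V'$ is a tensor product, in which $j$ acts only on the first factor and $\eta$ only on the second.
Therefore
\begin{equation}\label{eq:cell}
\Theta_C(\eta v)=\vartheta^+(\eta)\,\sw(\eta)\,\Theta_{C^\eta}(v).
\end{equation}

It remains to sum over $C$.
Let $f$ be a test function on the set of $v$ for which $\eta v$ is strongly regular, and let $U\subset G(F)$ be a compact open subgroup of volume $1$.
The eigenvalues of $1-\eta v$ on $\mfg/\mfg_\eta$ are units.
So $(u,v)\mapsto u\eta vu^{-1}$ is a submersion, and carries $du\,f(v)dv$ to a test measure on $\tilde G(F)$.
Evaluating $\Theta$ on this measure, and grouping the cells into $U$-orbits, gives
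\[
\int f(v)\,\Theta(\eta v)\,dv=\sum_C\int f(v)\,\Theta_C(\eta v)\,dv.
\]
The set $\mcO^\eta$ is a finite union of $G_\eta(F)$-orbits.
By \eqref{eq:cell}, the cells in the orbit of $X$ contribute $\vartheta^+(\eta)\sw(\eta)$ times the character of the representation $\pi(S^\natural,\vartheta)$ of $G_\eta(F)$, and likewise for the other orbits.
The normalizing factors for $\eta v\in\tilde G(F)$ and $v\in G_\eta(F)$ are equal, again because those eigenvalues are units.
Theorem \ref{thm:Kirillov} for $G_\eta$ finishes the proof.
\end{proof}

\subsection{The sign identity}
For topologically semisimple $g\in S^+(F)$, put
\[
c_\chi(g)=\gamma_\psi\bigl((\mfs^\perp)^g\bigr)\,d_\chi(g,X).
\]

\begin{lem}\label{lem:sign}
There is a continuous character $e_\chi\colon S^+(F)\to\{\pm1\}$ such that
\[
c_\chi(g)=c_\chi(1)\,\sw(g)\,e_\chi(g)
\]
for all topologically semisimple $g$.
If $\theta=1$ and $\chi=\chi'$, we can take $e_\chi=\epsilon$.
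\end{lem}

\begin{proof}
Both $c_\chi$ and $\sw$ are products over the orbits of $\Gamma\times\{\pm1\}$ in $\Phi_\res$.
We treat the orbit of one $\beta$, and write $c$, $\sw$ and $V$ for its contributions.

If $\beta$ is asymmetric, then $c=1$, since $\chi_\beta$ is trivial and the quadratic space is hyperbolic.
By (W1), $\sw$ is the restriction of a character.

Let $\beta$ be symmetric.
Put $E=F_\beta$ and $M=\mfg_\beta(E)$, choose $\tau\in\Gamma$ with $\tau\beta=-\beta$, and drop the index $\beta$ from $\chi_\beta$, $\kappa_\beta$ and $\lambda_\beta$.
The group $S^+(F)$ preserves the Hermitian form $h$ and the skew-Hermitian form $b$ on $M$ given by
\[
h(v,v')=\langle v,\tau v'\rangle,\qquad b(v,v')=\langle X,[v,\tau v']\rangle=d\beta(X)\,h(v,v').
\]
The summand of $\mfs^\perp(F)$ that we are considering is $M$, and $\frac12\langle\,,\rangle$ restricts on it to the quadratic form $\Tr_{F_{\pm\beta}/F}h(v,v)$.
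A prime will denote the image of $1-g$.
By \eqref{eq:Weil-index} and \eqref{eq:d-pair},
\begin{equation}\label{eq:c}
c(g)=\lambda^{\dim M^g}\,\chi\bigl(\det(-b\mid M^g)\bigr)\,\chi\bigl(\det(1-g\mid M')\bigr).
\end{equation}

Choose a uniformizer $\varpi$ of $E$ with $\tau\varpi=\varpi$ if $\beta$ is unramified and $\tau\varpi=-\varpi$ if it is ramified.
Let $L=M_{\x,r/2}$ and $L^\perp=\{v:b(v,L)\subset\mfp_E\}$.
Genericity gives $L^\perp=M_{\x,r/2+}$, as one sees on root spaces over a tame splitting field.
So $\varpi L\subset L^\perp\subset L$, and we have two spaces over the residue field of $E$ with non-degenerate forms:
\[
V=L/L^\perp\ \text{ with }\ b\bmod\varpi,\qquad Q=L^\perp/\varpi L\ \text{ with }\ \varpi^{-1}b\bmod\varpi.
\]
Since $g$ acts with order prime to $p$, we have $L=L^g\perp L'$.
A lift of a basis of $V^g$ spans a unimodular summand of $L^g$, and $\varpi^{-1}b$ is unimodular on its orthogonal complement.
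Thus:
\begin{itemize}
\item $\det(b\mid M^g)$ is $\varpi^{\dim Q^g}$ times a unit with residue $\disc V^g\cdot\disc Q^g$, where $\disc$ is the Gram determinant;
\item $\det(1-g\mid M')$ is a unit with residue $\det(1-g\mid V')\det(1-g\mid Q')$.
\end{itemize}

Suppose that $\beta$ is unramified.
Then $\lambda=-1$, $\chi(\varpi)=-1$, and $\chi$ is trivial on units.
So $c(g)=(-1)^{\dim V^g}$ and $c(g)/c(1)=(-1)^{\dim V'}$.
By (W2), this is $\sw(g)$ times the character $\sgn\det(g\mid V)$.

Suppose that $\beta$ is ramified.
Then $V$ is symplectic, $Q$ is orthogonal, and $\chi$ is $\sgn$ on units.
We have $\lambda^2=\sgn(-1)$.
The number $\nu=\lambda\chi(-\varpi)$ is $\pm1$, because $-\varpi^2$ is a norm.
As $\dim V^g$ is even and $\disc V^g$ is a square, \eqref{eq:c} gives
\[
\frac{c(g)}{c(1)}=\sgn\bigl((-1)^{\dim V'/2}\det(1-g\mid V')\bigr)\cdot\nu^{\dim Q'}\cdot\sgn\bigl(\disc Q'\cdot\det(1-g\mid Q')\bigr).
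\]
The first factor is $\sw(g)$ by (W3).
The second is a character, since $\det(g\mid Q)=(-1)^{\dim Q'}$.
In the third, $\disc Q'\cdot\det(1-g\mid Q')$ is, modulo squares, the discriminant of the Wall form of $g$.
This is the spinor norm of $g$, which is a homomorphism on $\mathrm O(Q)$ \cite[Chapter 11]{Tay92}.
The first assertion follows.

Finally let $\theta=1$ and $\chi=\chi'$, so that $\beta=\alpha$ is a root and $\mfg_\alpha$ is a line.
For asymmetric or unramified $\alpha$, the character we found is $\epsilon_\alpha$ by definition.
For ramified $\alpha$, we have $V=0$, and $Q$ is spanned by a generator $v$ of $L$.
The character is trivial where $\alpha(s)$ has residue $1$, and elsewhere it equals
\[
\nu\,\chi'_\alpha\bigl(2\varpi^{-1}b(v,v)\bigr)=\lambda\,\chi'_\alpha(-2\langle X,H_\alpha\rangle)\,f(\alpha)=\lambda^2\kappa(-1)f(\alpha)=f(\alpha).\qedhere
\]
\end{proof}

\subsection{The formula for members of a packet}

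\begin{thm}\label{thm:TCF}
Let $\chi$ be as in Section \ref{subsec:tori}, and let $\phi=\Lj_\chi\circ\phi_{\vartheta_\chi}$ be toral.
Suppose that $\vartheta_\chi$ is represented by $X\in\mfs^\natural(F)$ and extends to a character $\vartheta_\chi^+$ of $S^+(F)$.
Then $\pi_X$ is $\theta$-stable.
For a suitable extension, $\Phi_{\tilde\pi_X}$ vanishes at unbounded elements and has a coefficient function supported on the $G(F)$-conjugates of the pairs $(\eta,X)$, with
\[
A(\eta,X)=C\,\vartheta_\chi^+(\eta)\,d_\chi(\eta,X).
\]
Here $C\neq0$ is a constant, equal to $(\gamma_\psi(\mfg)\,d_\chi(1,X))^{-1}$ if $\theta=1$.
\end{thm}

\begin{proof}
We first show that $e_\chi\vartheta_\chi=\epsilon\vartheta_{\chi'}$ on $S(F)$.
Let $s\in S(F)$ be topologically semisimple.
Apply Lemma \ref{lem:sign} to $(\theta,\chi)$ and to $(1,\chi')$, and divide.
This shows that $d_\chi(s,X)/d_{\chi'}(s,X)$ is a constant multiple of $e_\chi(s)/\epsilon(s)$.
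By \eqref{eq:chi-indep} at $s\exp(p^{2k}X)$ with $k$ large, and \eqref{eq:d-scale}, it is also a constant multiple of $\vartheta_{\chi'}(s)/\vartheta_\chi(s)$.
Taking $s=1$ shows that the constants are equal.
So the two characters agree on topologically semisimple elements.
They also agree on the pro-$p$ group $S(F)_{0+}$, and these elements together generate $S(F)$.

Hence $\vartheta^+=e_\chi\vartheta_\chi^+$ extends the character that defines $\pi_X$.
Apply Proposition \ref{prop:descent} to it.
Since $\gamma_\psi(\mfg_\eta)=\gamma_\psi(\mfs^\natural)\gamma_\psi((\mfs^\perp)^\eta)$, Lemma \ref{lem:sign} gives the formula, with $C^{-1}=\gamma_\psi(\mfs^\natural)c_\chi(1)$.
\end{proof}

\section{Framework of twisted endoscopy}\label{sec:endoscopy}

We fix an endoscopic datum $(H,{}^LH,\hat s,\xi)$ with $\hat s\in\hat T$ and $\Ad(\hat s)\circ{}^L\theta\circ\xi=\xi$, as in \cite[\S5.1]{Oi26}.
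It identifies a maximal torus of $H$, over $\overline F$, with the coinvariants $\bbT=T_\theta$, and the Weyl group $\Omega_H$ with a subgroup of $\Omega^\theta$.
The two Galois actions on $\bbT$ differ by elements of $\Omega^\theta$.
So $H$ is tame, and $\mcW_H=\Omega_H\rtimes\Gamma$ is a subgroup of $\mcW=\Omega^\theta\rtimes\Gamma$.
We identify $\mft=\Lie\bbT$ with $\Lie(T)^\theta$ by the projection.

\begin{rem}
We take $\xi$ to be trivial on $P_F$, as is done in \cite[\S6.3]{Kal19} and tacitly in \cite{Oi26}.
Nothing is lost.
In general $\xi|_{P_F}$ is given by an equivariant homomorphism to $Z(\hat H)$.
This extends to a cocycle of $W_F$, because $P_F$ has a complement.
Dividing $\xi$ by the cocycle twists $\Delta$ and $\Pi^H_{\phi_H}$ by inverse characters of $H(F)$, so the right side of \eqref{eq:TECR} does not change.
\end{rem}

\subsection{Norm correspondence}\label{subsec:norm}
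A \emph{frame} of a semisimple $\delta\in\tilde G(F)$ is a $\delta$-stable Borel pair of $G_{\overline F}$.
Conjugating it to the pinned pair moves $\delta$ into $T\theta$, and so gives a \emph{coordinate} $\mu\in\bbT(\overline F)$.
A frame of a pair $(\eta,Z)$ is a frame of $\eta$ whose torus has $Z$ in its Lie algebra.
It gives coordinates $(\mu,z)\in\bbT\times\mft$.
As the frame varies, the coordinates run through an $\Omega^\theta$-orbit.
The same definitions apply to $H$, with $\Omega_H$ in place of $\Omega^\theta$.

An element is strongly regular exactly when its coordinate has trivial stabilizer in $\Omega^\theta$ \cite[\S3.3]{KS99}.
We call a pair \emph{regular} under the same condition.
In either case the torus of a frame is defined over $F$.
The stabilizer of the coordinates in $\mcW$ is then a copy of $\Gamma$, and gives the Galois action on this torus.

A \emph{norm} of a strongly regular element or a regular pair is an element or pair in $H$ that has the same coordinates in a suitable frame.
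Norms are counted up to stable conjugacy, that is, by the $\Omega_H$-orbits of their coordinates.
As $H$ is quasi-split, every Galois action by elements of $\mcW_H$ occurs on a maximal torus of $H$ \cite[Corollary 2.2]{Kot82}.
Therefore
\begin{equation}\label{eq:norms}
\{\text{norms}\}=\{\text{points of $\mcW_H\backslash\mcW=\Omega_H\backslash\Omega^\theta$ fixed by this copy of $\Gamma$}\},
\end{equation}
where the coset of $w$ corresponds to the $w$-translate of the coordinates.

Suppose that $Z$ is topologically nilpotent and $\eta\exp Z$ is strongly regular.
Then $(\eta,Z)$ is regular, and $(\mu,z)$ and $\mu\exp z$ have the same stabilizer in $\mcW$.
So $(y,Y)\mapsto y\exp Y$ is a bijection from the norms of $(\eta,Z)$ to those of $\eta\exp Z$.

A \emph{diagram} for $(y,\eta)$ consists of frames of $y$ and $\eta$, with $F$-rational tori $S_H$ and $S$, that give the same coordinate and the same Galois action \cite[\S3.2]{Wal08}.
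It defines $F$-rational maps $\mcN\colon S\to S_H$ and $\mcN\colon\tilde S\to S_H$ with $\mcN(s\delta)=\mcN(s)\mcN(\delta)$.
The frames in which a regular pair and one of its norms have equal coordinates form a diagram.

\subsection{Transfer factor}\label{subsec:factor}
Our $\Delta$ is the factor $\Delta'$ of \cite{KS12} with $\Delta_{\mathrm{IV}}$ removed; its normalization is immaterial.
Let $S_H$ be a maximal torus of $H$ with a Borel subgroup containing it.
Let $S$ be the twist of $T$ by the same Galois action, and let $\mcN\colon S\to S_H$ be the projection.
Minimal $\chi$-data for $\Phi_\res$ give $\chi$-data for $\Phi$, as in Section \ref{subsec:tori}.
They also give minimal $\chi$-data for the roots of $S_H$, which are indexed by a subset of $\Phi_\res$.
We get $\Lj^H_\chi$ and $d^H_\chi$ for $H$.
Define a cocycle $a\colon W_F\to\hat S$ by
\[
\xi\circ\Lj^H_\chi(1\rtimes w)=a(w)\,\Lj_\chi(1\rtimes w).
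\]
It is trivial on $P_F$, so the corresponding character $\bfa$ of $S(F)$ is trivial on $S(F)_{0+}$.
By definition, for every character $\vartheta_H$ of $S_H(F)$,
\begin{equation}\label{eq:parameter}
\xi\circ\Lj^H_\chi\circ\phi_{\vartheta_H}=\Lj_\chi\circ\phi_{\vartheta},\qquad\vartheta=\bfa\cdot(\vartheta_H\circ\mcN).
\end{equation}

\begin{lem}\label{lem:factor}
Suppose that $S$ and $S_H$ are the tori of a diagram.
There is a function $\tilde\bfa\colon\tilde S(F)\to\C^\times$, with $\tilde\bfa(s\delta)=\bfa(s)\tilde\bfa(\delta)$ for $s\in S(F)$, such that
\[
\Delta(\mcN\delta,\delta)=\tilde\bfa(\delta)\,d_\chi(\delta)/d^H_\chi(\mcN\delta)
\]
for all strongly regular $\delta\in\tilde S(F)$.
\end{lem}

\begin{proof}
We read off the terms in \cite[\S\S4.2--4.4, 5.3]{KS99}.
The term $\Delta_{\mathrm I}$ depends only on the tori.
In the notation used there, $\det(1-\delta\mid\mfg_\beta)$ is $1+N\alpha(\delta^*)$ if $\beta$ is twice a restricted root, and $1-N\alpha(\delta^*)$ otherwise.
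So $\Delta_{\mathrm{II}}$ is a constant multiple of $d_\chi/d_\chi^H$.
The term $\Delta_{\mathrm{III}}$ is the value of a character on a class in $H^1(F,S_{\mathrm{sc}}\to S)$.
Replacing $\delta$ by $s\delta$ multiplies this class by the image of $s$.
By \cite[\S4.3]{KS12}, this multiplies $\Delta_{\mathrm{III}}^{-1}$, the term occurring in $\Delta'$, by the value at $s$ of the character attached to a cocycle $a^1$.
This cocycle is defined like $a$, but with $\Lj_\chi$ replaced by the Langlands--Shelstad embedding for the group $\hat G^1=(\hat G^{\hat\theta})^\circ$.
We must show that $a^1$ is cohomologous to $a$.

The two embeddings send $1\rtimes w$ to $r(w)n(w)\rtimes w$ and $r^1(w)n^1(w)\rtimes w$.
Here $n(w)$ and $n^1(w)$ are the Tits lifts to $\hat G$ and $\hat G^1$ of the same element of $\Omega^\theta$.
By \cite[Lemma 3.5.1]{KS12}, they are conjugate under the $\Gamma$-fixed element $\prod_{\alpha>0}\alpha(\sqrt{b_\alpha})$ of $\hat T$, where $b_\alpha\in\{1,\frac12\}$ is as in that lemma.
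So they differ by a coboundary.

By its construction \cite[(2.4), (2.5)]{LS87}, $r=\prod_{\alpha>0}\alpha(r_\alpha)$ for a cochain $(r_\alpha)$ with values in the torus $\{(z_\alpha)\in(\C^\times)^\Phi:z_{-\alpha}=z_\alpha^{-1}\}$.
This cochain has two properties.
\begin{itemize}
\item The $\alpha$-component of its coboundary at $(w,w')$ is a sign that depends only on the signs of $\alpha$, $w^{-1}\alpha$ and $(ww')^{-1}\alpha$.
\item On $W_{F_\alpha}$, the component $r_\alpha$ is the character $\chi_\alpha$.
\end{itemize}
The same holds for $r^1$ and a cochain $(r^1_\beta)$ indexed by the indivisible restricted roots.
For $\alpha\in\Phi$, let $\beta(\alpha)$ be the indivisible restricted root of which $\alpha$ restricts to a positive multiple.
The coroot of $\hat G^1$ indexed by $\beta$ is the sum of the $\alpha$ with $\beta(\alpha)=\beta$.
So $r^1=\prod_{\alpha>0}\alpha(r^1_{\beta(\alpha)})$.
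The cochain $(r^1_{\beta(\alpha)})_\alpha$ has both properties, the second because $\chi_\alpha=\chi_{\beta(\alpha)}\circ\Nr$.
Its quotient by $(r_\alpha)$ is thus a cocycle whose $\alpha$-component is trivial on $W_{F_\alpha}$ for all $\alpha$.
Such a cocycle is a coboundary, by Shapiro's lemma and the vanishing of $H^1(\Z/2\Z,\C^\times)$ for the action by inversion.
\end{proof}

Let $(y,Y)$ be a norm of a regular pair $(\eta,Z)$.
By Lemma \ref{lem:factor} and \eqref{eq:d-scale}, $\Delta(y\exp p^{2k}Y,\eta\exp p^{2k}Z)$ is independent of $k$, as long as $p^{2k}Z$ is topologically nilpotent and $\eta\exp p^{2k}Z$ is strongly regular.
These conditions hold for large $k$.
The common value is
\begin{equation}\label{eq:factor-pair}
\Delta(y,Y;\eta,Z)=\tilde\bfa(\eta)\,d_\chi(\eta,Z)/d^H_\chi(y,Y).
\end{equation}
For stably invariant functions $\Phi$ of elements of $H(F)$ and $A$ of pairs in $H$, put
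\[
\tran\Phi(\delta)=\sum_\gamma\Delta(\gamma,\delta)\Phi(\gamma),\qquad
\tran A(\eta,Z)=\sum_{(y,Y)}\Delta(y,Y;\eta,Z)A(y,Y).
\]
Both sums run over norms.

\section{Descent and transfer of coefficient functions}\label{sec:transfer}

Fix a topologically semisimple $\eta\in\tilde G(F)$.
A diagram $\mfd$ for $(y,\eta)$ identifies Cartan subalgebras of $\mfh_y$ and $\mfg_\eta$.
Say that $Y\in\mfh_y(F)$ and $Z\in\mfg_\eta(F)$ are \emph{$\mfd$-related} if they are conjugate, under $H_y(\overline F)$ and $G_\eta(\overline F)$, to the same element of this subalgebra.
If $(\eta,Z)$ is regular, $(y,Y)$ is then one of its norms.

\subsection{Counting norms}

\begin{lem}\label{lem:count}
There are finitely many diagrams $\mfd$, for elements $(y_\mfd,\eta)$ with $H_{y_\mfd}$ quasi-split, and integers $m_\mfd>0$, with the following property.
For every regular pair $(\eta,Z)$ and every function $f$ of its norms,
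\[
\sum_{(y,Y)}f(y,Y)=\sum_\mfd\frac1{m_\mfd}\sum_Yf(y_\mfd,Y),
\]
where $Y$ runs over the stable classes in $\mfh_{y_\mfd}(F)$ that are $\mfd$-related to $Z$.
\end{lem}

\begin{proof}
Fix a frame of $\eta$, with coordinate $\mu$.
It identifies the Weyl group $\Omega_\eta$ of $G_\eta$ with a subgroup of $\Omega^\theta$, and $\mft/\Omega_\eta$ with the set of semisimple classes of $\mfg_\eta$.
Compose elements of $\Gamma$ with conjugations by $G_\eta(\overline F)$ so that they preserve the torus of the frame.
The resulting maps form a subgroup $\mcW_\eta\subset\mcW$.
It is an extension of $\Gamma$ by $\Omega_\eta$, fixes $\mu$, and induces the Galois action on $\mft/\Omega_\eta$.
The class of $Z$ is a free $\Omega_\eta$-orbit $\mcZ\subset\mft$.
For $z\in\mcZ$, the stabilizer $\Gamma_z$ of $(\mu,z)$ in $\mcW$ lies in $\mcW_\eta$.
By \eqref{eq:norms}, the norms of $(\eta,Z)$ correspond to the $\Omega_\eta$-orbits of couples $(o,z)$, where $z\in\mcZ$ and $o\in\Omega_H\backslash\Omega^\theta$ is fixed by $\Gamma_z$.

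For $o=\Omega_Hw$, let $\Omega_o$ be the Weyl group of the connected centralizer of $w\mu$ in $H$, conjugated by $w^{-1}$.
The roots of this centralizer are proportional to roots of $G_\eta$ \cite[\S3.3]{Wal08}, so $\Omega_o\subset\Omega_\eta$.
The stabilizer of $o$ in $\mcW_\eta$ normalizes $\Omega_o$.
Define the \emph{type} of $(o,z)$ to be $(o,\mcV)$, where $\mcV$ is the group $\Omega_o\Gamma_z$.
Only finitely many types occur as $Z$ varies, since $F$ has finitely many extensions of each degree.
We attach a diagram to each $\Omega_\eta$-class of types.

Fix a type $(o,\mcV)$, and let $m$ be the index of $\Omega_o$ in its stabilizer in $\Omega_\eta$.
The norms of $(\eta,Z)$ whose types are conjugate to $(o,\mcV)$ are the orbits of this stabilizer on
\[
\mcZ_\mcV=\{z\in\mcZ:\Gamma_z\subset\mcV\}.
\]
The action is free, so $\mcZ_\mcV/\Omega_o$ covers each of these norms exactly $m$ times.

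Now choose a couple $(o,z_0)$ of this type, coming from some $Z_0$.
Its norm has a representative $(y,Y_0)$ with $H_y$ quasi-split \cite[Lemma 3.3 and Corollary 2.2]{Kot82}.
Let $\mfd$ consist of the frames of $(y,Y_0)$ and $(\eta,Z_0)$ with coordinates $w(\mu,z_0)$.
The Galois action on the semisimple classes of $\mfh_y$ is induced by $w\mcV w^{-1}$.
So, for every $Z$, the map $z\mapsto wz$ identifies $\mcZ_\mcV/\Omega_o$ with the set of $\Gamma$-stable classes in $\mfh_y$ that are $\mfd$-related to $Z$.
Each of these has a rational point, by Kostant's section for the quasi-split group $H_y$.
Take $m_\mfd=m$.
\end{proof}

\subsection{Waldspurger's descent theorems}
Let $\mfd$ be a diagram for $(y,\eta)$ with $H_y$ quasi-split.
Put $G'=G_{\eta,\mathrm{sc}}\times Z(G_\eta)^\circ$.
Waldspurger \cite[\S\S3.5--3.8]{Wal08} attaches to $\mfd$ an ordinary endoscopic group $H'$ of $G'$.
The groups $H'$ and $H_y$ have the same Cartan subalgebra, with the same Galois action and proportional roots; their simply connected covers form a non-standard endoscopic pair.
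This gives a bijection $Y\mapsto Y'$ between their regular semisimple stable classes.
An element $Y$ is $\mfd$-related to $Z$ if and only if $Y'$ and $Z$ correspond for $(H',G')$.
Let $\Delta_{H',G'}$ be the Lie algebra transfer factor without $\Delta_{\mathrm{IV}}$.

\begin{thm}[Waldspurger, Ng\^o]\label{thm:WN}
For sufficiently regular elements, the following hold.
\begin{enumerate}
\item \cite[Th\'eor\`eme 3.9]{Wal08}, \cite[III.5]{MW16}.
For $\mfd$-related $Y,Z$ near $0$, $\Delta(y\exp Y,\eta\exp Z)$ is a constant multiple of $\Delta_{H',G'}(Y',Z)$.
\item \cite[Proposition 1.8]{Wal08}, \cite{Ngo10}.
$S\mcD^{H_y}(X_H,Y)=S\mcD^{H'}(X_H',Y')$.
\item \cite[1.2]{Wal97}, \cite{Wal06,Ngo10}.
With $Y'$ running over stable classes and $X$ over $G'(F)$-classes,
\[
\sum_{Y'}\Delta_{H',G'}(Y',Z)\,S\mcD^{H'}(X_H',Y')=\sum_X\Delta_{H',G'}(X'_H,X)\,\mcD^{G'}(X,Z).
\]
\end{enumerate}
\end{thm}

The regularity required is that $\eta\exp Z$ be strongly regular in (1), and that all elements be regular for $G_\eta$ in (2) and (3).
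Part (2) is usually stated for simply connected groups.
The common centre $\mathfrak z$ multiplies both sides by $\gamma_\psi(\mathfrak z)\psi(\langle X_{H,\mathfrak z},Y_{\mathfrak z}\rangle)$.
Isogenies have no effect, since $S\mcD$ comes from the Liouville measure on all rational points of a geometric orbit.
For the same reason we may replace $G'$ by $G_\eta$ on the right side of (3), as the transfer factor is $G_\eta(F)$-invariant by (1).

Put $\Delta_\mfd(Y,Z)=\Delta(y,Y;\eta,Z)$ if $Y$ and $Z$ are $\mfd$-related, and $\Delta_\mfd(Y,Z)=0$ otherwise.
Both $\Delta_\mfd$ and $\Delta_{H',G'}$ are unchanged when their arguments are multiplied by $p^2$ (see \cite[2.3]{Wal97} for the latter).
So they are proportional on all regular pairs, and Theorem \ref{thm:WN} becomes
\begin{equation}\label{eq:Lie}
\sum_Y\Delta_\mfd(Y,Z)\,S\mcD^{H_y}(X_H,Y)=\sum_{X\in\mfg_\eta(F)/G_\eta(F)}\Delta_\mfd(X_H,X)\,\mcD^{G_\eta}(X,Z).
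\end{equation}

\subsection{Transfer of coefficient functions}

\begin{prop}\label{prop:commute}
Let $\Phi$ be a stably invariant function on the strongly regular elements of $H(F)$, with a stably invariant coefficient function $A$.
Suppose that $A$ is supported on a class in $\mfh$ whose coordinate is regular in $\mfg$.
Then $\tran\Phi$ has coefficient function $\tran A$.
\end{prop}

\begin{proof}
Below, $Y$ and $X_H$ run over stable classes in $\mfh_{y_\mfd}(F)$, and $X$ over $G_\eta(F)$-classes in $\mfg_\eta(F)$.
We use Lemma \ref{lem:count} for $(\eta,Z)$, then \eqref{eq:Lie}, and then Lemma \ref{lem:count} for $(\eta,X)$:
\begin{align*}
\tran\Phi(\eta\exp Z)
&=\sum_\mfd\frac1{m_\mfd}\sum_Y\Delta_\mfd(Y,Z)\sum_{X_H}A(y_\mfd,X_H)\,S\mcD^{H_{y_\mfd}}(X_H,Y)\\
&=\sum_X\Bigl(\sum_\mfd\frac1{m_\mfd}\sum_{X_H}\Delta_\mfd(X_H,X)\,A(y_\mfd,X_H)\Bigr)\mcD^{G_\eta}(X,Z)\\
&=\sum_X\tran A(\eta,X)\,\mcD^{G_\eta}(X,Z).\qedhere
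\end{align*}
\end{proof}

\section{Twisted endoscopic character relation}\label{sec:TECR}

\subsection{Proof of the relation}
Let $\phi=\xi\circ\phi_H$ be toral of depth $r$.

\begin{lem}\label{lem:toral}
The parameter $\phi_H$ is toral of depth $r$.
\end{lem}

\begin{proof}
It is clearly discrete and trivial on $I_F^{r+}$.
The group $\phi_H(P_F)$ is a finite abelian $p$-subgroup of $\hat H$.
It normalizes a maximal torus of $\hat H$ \cite[II.5.16]{SS70}, and lies in that torus because $p\nmid|\Omega_H|$.
The centralizer of the torus in $\hat G$ is a maximal torus centralizing $\phi(I_F^r)$, so it is the whole centralizer of $\phi(I_F^r)$.
Now intersect with $\hat H$.
\end{proof}

\begin{thm}\label{thm:main}
Put $\Phi_H=\sum_{\pi_H\in\Pi^H_{\phi_H}}\Phi_{\pi_H}$.
On the strongly regular elements of $\tilde G(F)$, the function $\tran\Phi_H$ is a linear combination of the $\Phi_{\tilde\pi}$ for $\theta$-stable $\pi\in\Pi_\phi^G$.
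\end{thm}

\begin{proof}
By Lemma \ref{lem:toral}, $\phi_H$ factors through ${}^LS_H$ for an elliptic maximal torus $S_H$ of $H$.
Choose a Borel subgroup containing $S_H$, and let $S$, $\chi$ and $\bfa$ be as in Section \ref{subsec:factor}.
Write $\phi_H=\Lj^H_\chi\circ\phi_{\vartheta_H}$.
Let $X_H$ represent $\vartheta_H$, and let $x_0\in\mft$ be its coordinate.
By \eqref{eq:parameter},
\[
\phi=\Lj_\chi\circ\phi_{\vartheta_\chi},\qquad\vartheta_\chi=\bfa\cdot(\vartheta_H\circ\mcN).
\]
Since $\bfa$ is trivial on $S(F)_{0+}$, the character $\vartheta_\chi$ is represented by $x_0$.
The torus $S$ embeds in the quasi-split group $G$, and $\phi$ is toral.
So $S$ is elliptic and $x_0$ is regular in $\mfg$.

Apply Theorem \ref{thm:TCF}, with $\theta=1$, to each member of $\Pi^H_{\phi_H}$.
It shows that $\Phi_H$ has a coefficient function $A_H$, supported on the stable class of $X_H$, with
\[
A_H(y,X_H)=C_H\,\vartheta_H(y)\,d^H_\chi(y,X_H).
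\]
The same formula, with the same $C_H$, holds for every stable conjugate of $X_H$.
So $A_H$ is stably invariant.
By Proposition \ref{prop:commute}, $\tran\Phi_H$ has coefficient function $\tran A_H$.

This function is supported on pairs $(\eta,X)$ with $X$ in the set $\mcX$ of rational elements geometrically conjugate to $x_0$.
Fix $X\in\mcX$ whose stabilizer $\tilde S$ in $\tilde G$ has a rational point.
There is a unique Borel pair in which $X$ has coordinate $x_0$, and $\tilde S$ preserves it because $\theta$ fixes $x_0$.
The Galois action on its torus fixes $x_0$, and this determines the action.
So the torus is $S$, and together with $S_H$ it forms a diagram.

Let $\eta\in\tilde S(F)$ be topologically semisimple.
As $x_0$ has trivial stabilizer in $\Omega^\theta$, the only norm of $(\eta,X)$ in the support of $A_H$ is $(\mcN\eta,X_H)$.
In \eqref{eq:factor-pair} the factor $d_\chi^H$ cancels the one in $A_H$, and we get
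\[
\tran A_H(\eta,X)=C_H\,\tilde\bfa(\eta)\,\vartheta_H(\mcN\eta)\,d_\chi(\eta,X).
\]

The function $\delta\mapsto\tilde\bfa(\delta)\vartheta_H(\mcN\delta)$ on $\tilde S(F)$ transforms by $\vartheta_\chi$ under translation by $S(F)$.
It is invariant under conjugation by $S(F)$, by Lemma \ref{lem:factor} and the invariance of $\Delta$.
Hence $\vartheta_\chi$ is fixed by $\tilde S(F)$.
Since $S^+(F)/S(F)$ is cyclic, $\vartheta_\chi$ extends to a character $\vartheta_\chi^+$ of $S^+(F)$, and our function is a constant multiple of $\vartheta^+_\chi$.
By Theorem \ref{thm:TCF}, $\pi_X\in\Pi_\phi^G$ is $\theta$-stable, and on the pairs lying over the $G(F)$-orbit of $X$ the function $\tran A_H$ is a constant multiple of the coefficient function of $\Phi_{\tilde\pi_X}$.
Summing over the finitely many orbits in $\mcX$ proves the theorem on bounded elements.

At an unbounded $\delta$, each $\Phi_{\tilde\pi_X}$ vanishes.
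The norms of $\delta$ are unbounded modulo $\mcN(Z_G)$.
But $S_H/\mcN(Z_G)$ is anisotropic, so the members of $\Pi^H_{\phi_H}$ are induced from subgroups that are bounded modulo $\mcN(Z_G)$.
Thus $\tran\Phi_H(\delta)=0$ as well.
\end{proof}

\subsection{A consequence}
Let $H$ be a quasi-split symplectic or special orthogonal group, and let $N$ be the dimension of the standard representation of $\hat H$.
In the even orthogonal case, representations are taken up to the outer automorphism, and distributions are evaluated on functions invariant under it.
For a discrete parameter $\phi_H$, with $N$-dimensional representation $\phi$, Arthur's packet has the following properties \cite[Theorems 1.5.1 and 2.2.1, Corollary 2.1.2]{Art13}.
\begin{enumerate}
\item[(a)] Its cardinality is the order of $Z_{\hat H}(\phi_H)/Z(\hat H)^\Gamma$.
\item[(b)] The sum of its characters is the unique stable distribution that transfers to the normalized twisted character of the representation of $\GL_N(F)$ with parameter $\phi$.
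\item[(c)] If $\phi_H$ factors through an endoscopic group $H_1\times H_2$, then the product of the stable characters for $H_1$ and $H_2$ transfers to a signed sum of the characters of all its members.
\end{enumerate}
For toral $\phi_H$, Kaletha's packet also satisfies (a) \cite[\S5.3]{Kal19}.

\begin{thm}\label{thm:Arthur}
Suppose that $p\geq(2+e_F)(N+1)$ and that $\phi_H$ is toral.
Then Kaletha's packet maps bijectively onto Arthur's.
\end{thm}

\begin{proof}
We use induction on $N$.
For a torus, both correspondences are given by class field theory, so assume that $H$ is not a torus.
By (a), it is enough to show that each member of Arthur's packet comes from Kaletha's.

Let $r$ be the depth, and let $\phi_1$ be an irreducible constituent of $\phi$ that is non-trivial on $I_F^r$.
It is self-dual, and its restriction to $I_F^r$ is a sum of conjugate non-trivial characters of $p$-power order.
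These occur in inverse pairs, so $\dim\phi_1$ is even.

Suppose that $\phi_1\ne\phi$.
The element acting by $-1$ on $\phi_1$ and by $1$ on its complement lies in $\hat H$ and is not central.
So $\phi_H$ factors through an endoscopic group $H_1\times H_2$ with smaller factors.
The parameters of the factors are toral by Lemma \ref{lem:toral}, so by induction their two stable characters agree.
By (c) and Theorem \ref{thm:main} with $\theta=1$, a signed sum of all the characters in Arthur's packet lies in the span of those in Kaletha's.
Linear independence of characters gives the claim.

Suppose that $\phi_1=\phi$.
Then $N$ is even, and the weights $\pm e_i$ of $\phi$ are non-trivial on $I_F^r$.
So are the $2e_i$, as $p$ is odd, and so are the roots $e_i\pm e_j$, by torality.
Hence the weights restrict to distinct characters of $I_F^r$, and $\phi$ is toral for $\GL_N$.
Kaletha's packet for $\phi$ consists of the representation given by the usual correspondence for $\GL_N$ \cite[Theorem 1.1]{OT21}.
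By Theorem \ref{thm:main} and (b), Kaletha's stable character for $\phi_H$, which is not zero, is a multiple of Arthur's.
Linear independence again gives the claim.
\end{proof}

\end{document}
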